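# Local measures of the Gaussian free field and the absence of volume in supercritical Liouville quantum gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bhatia, Gwynne and Sung proved that for background charge $Q\in(0,2)$, no nonzero locally finite measure is locally determined by the Gaussian free field (GFF) and obeys the coordinate change rule of Liouville quantum gravity (LQG). We replace the coordinate change rule by translation covariance alone and classify all such measures: they are the mixtures of Gaussian multiplicative chaos measures with parameters in $[-2,2]$. No moment or Weyl scaling assumption is made. This gives a sharp quantitative form of non-existence for $Q<2$, and uniqueness of the LQG measure for $Q\ge2$. We also answer a question of those authors by showing that, for $Q<2$, no local covariant measure is finite and positive on LQG metric balls. Finally, we extend their branched polymer theorem to all critical weight sequences.

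## 1. Results

### 1.1 Setting

A *field* is a random distribution on a planar domain whose law is locally absolutely continuous with respect to that of the GFF. A *local measure* is a family of measurable maps $h\mapsto\mathfrak m_h$, one for each domain, from distributions to positive Borel measures, such that for every field $h$:

- **(L)** for each subdomain $V$, a.s. $\mathfrak m_h|_V=\mathfrak m_{h|_V}$;
- **(T)** for each $b\in\mathbb C$, a.s. $\mathfrak m_{h(\cdot+b)}=\mathfrak m_h(\cdot+b)$.

It is *$Q$-covariant* if also

- **(S)** for each $r>0$, a.s. $\mathfrak m_{h(r\cdot)+Q\log r}=\mathfrak m_h(r\,\cdot)$.

Write $h_\varepsilon(z)$ for circle averages. The basic examples of local measures are the chaos measures
$$\mu^\gamma_h=\lim_{\varepsilon\to0}\varepsilon^{\gamma^2/2}e^{\gamma h_\varepsilon(z)}dz\quad(|\gamma|<2),\qquad \mu^{\pm2}_h=\lim_{\varepsilon\to0}\sqrt{\log(1/\varepsilon)}\,\varepsilon^2e^{\pm2h_\varepsilon(z)}dz .$$

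### 1.2 Previous results

To my knowledge, the best results on these questions are the two main theorems of Bhatia, Gwynne and Sung [BGS].

**Non-existence** [BGS, Theorem 1.5]. Let $Q\in(0,2)$. A local measure obeying the coordinate change rule for *all conformal maps* is either zero or infinite on every Euclidean open set. The proof uses the CLE$_4$ coupling of Ang and Gwynne [AG].

Supercritical LQG metric balls have empty Euclidean interior, so this says nothing about their mass. In [BGS, Remark 1.6] the authors ask whether such a measure can be finite on metric balls, and expect that it cannot. Pfeffer [Pf, Proposition 1.14] showed that these balls are not totally bounded, but this does not exclude finite mass.

**Branched polymers** [BGS, Theorem 1.4]. Their planar map model, conditioned to be finite, converges to the continuum random tree (CRT). They assume a weight sequence of type $a=2$ with an exact power tail, and several conditions on the rings. In a footnote in Section 4.1 they conjecture that slowly varying corrections to the tail can be allowed.

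On the uniqueness side, Shamov [Sh] characterizes subcritical chaos by its expectation and the Weyl rule $\mathfrak m_{h+f}=e^{\gamma f}\mathfrak m_h$. We assume neither.

### 1.3 New results

Put $w(\gamma)=2-|\gamma|$ for $|\gamma|<2$, and $w(\pm2)=1$.

**Theorem 1 (classification).** *Let $\mathfrak m$ be an a.s. locally finite local measure. There is a unique deterministic measure $\lambda$ on $[-2,2]$ with $\int w\,d\lambda<\infty$ such that, for every field $h$, a.s.*
$$\mathfrak m_h=\int_{[-2,2]}\mu_h^\gamma\,\lambda(d\gamma).$$
*Conversely, every such $\lambda$ defines a locally finite local measure.*

**Corollary 2.** *Let $\mathfrak m$ be a nonzero locally finite local measure. Suppose that for a single $r\ne1$, and some $Q>0$ and $\Delta\in\mathbb R$,*
$$\mathfrak m_{h(r\cdot)+Q\log r}=r^{-\Delta}\,\mathfrak m_h(r\,\cdot).$$

1. *If $Q<2$, then $\Delta\ge2-Q^2/2=(25-\mathbf c_{\mathrm L})/12>0$, where $\mathbf c_{\mathrm L}=1+6Q^2$. Equality holds exactly for the multiples of $\mu^Q$.*
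2. *If $Q\ge2$ and $\Delta=0$, then $\mathfrak m$ is a constant multiple of $\mu^\gamma$, where $\gamma\in(0,2]$ solves $Q=2/\gamma+\gamma/2$.*

*Proof.* By definition, $\mu^\gamma_{h(r\cdot)+Q\log r}=r^{Q\gamma-2-\gamma^2/2}\mu_h^\gamma(r\,\cdot)$. By uniqueness, $\lambda$ is carried by the roots of $2+\gamma^2/2-Q\gamma=\Delta$ in $[-2,2]$. ∎

Let $D_h$ be the LQG metric with background charge $Q$. A point is *singular* if it is at infinite distance from all other points. In the next theorem $\mathfrak m_h$ need not be $\sigma$-finite. So that the mass of a metric ball is a random variable, measurability in part (ii) means that $h\mapsto\int F(h,z)\,\mathfrak m_h(dz)$ is measurable for each jointly measurable $F\ge0$.

**Theorem 3 (metric balls).** *Let $Q\in(0,2)$, let $\mathfrak m$ be any $Q$-covariant local measure, and let $h$ be a whole-plane GFF.*

*(i) Either $\mathfrak m_h=0$ a.s., or a.s. every nonempty open set has infinite mass.*

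*(ii) Either a.s. the set of non-singular points has zero mass, or a.s. every $D_h$-ball with positive radius and non-singular centre has infinite mass.*

Part (i) is [BGS, Theorem 1.5] with only translations and dilations assumed. Part (ii) answers the question in [BGS, Remark 1.6].

For the last result, recall the model of [BGS, Definition 1.1]. Start from a $\mathbf q$-Boltzmann bipartite map with boundary half-length $p$, called the *gasket*. Into each inner face of half-degree $k$, glue an independent random ring with outer half-length $k$ and inner half-length $\ell\ge0$. Fill each ring by repeating the construction with $p=\ell$. Let $F(p)$ be the probability that the resulting map is finite.

**Theorem 4 (branched polymers).** *Let $\mathbf q$ be any critical weight sequence. Assume only that each ring has at most $C(k+\ell)$ vertices and that $F(p)<1$ for some $p$. Condition the map to be finite and let $p\to\infty$. With probability tending to one, every face of the gasket contains $O(\log p)$ vertices. The map, with distances multiplied by a suitable constant times $p^{-1/2}$, converges in law to the CRT in the Gromov–Hausdorff topology.*

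This drops the tail assumption on $\mathbf q$, and replaces five of the six ring conditions in [BGS, Definition 4.4] by $F\not\equiv1$. The footnote mentioned above records that $F<1$ persists under slowly varying corrections, so its conjecture follows. Our proof replaces Section 6 of [BGS] and reuses the final deduction in their Section 7.

**Method and credits.** For Theorem 1 we study the field seen from an $\mathfrak m$-typical point, using Mecke's Palm measure [Me]. The main step, Proposition 9, derives a truncated first moment bound from local finiteness alone. It uses barriers and entropic repulsion in the manner of [Br, DRSV]. The identification step is a Martin boundary argument modelled on Widder's theorem [Wi]. The classification of fixed points of the smoothing transform [ABM] is an analogue on trees. Theorem 3 keeps the idea of [BGS] of finding infinitely many pieces of unit size, but finds them near points of thickness greater than $Q$, as in [Pf].

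## 2. Preliminaries

Let $\mathbb P$ be the law of the whole-plane GFF with $h_2(0)=0$. Its covariance in $B(0,2)$ is $\log(2/|z-w|)$. Let $\mathsf M$ be the infinite measure obtained by adding a constant distributed according to Lebesgue measure. It is translation invariant. By (L) and local absolute continuity, it suffices to prove Theorem 1 under $\mathsf M$.

We use the Markov property of the GFF and the following facts.

**(F1)** If $0\le G\le1$ and $\phi$ is a Cameron–Martin direction, then $\mathbb E\,G(h+\phi)\le(\mathbb E\,G(h))^{1/2}e^{\|\phi\|_\nabla^2/2}$. This is the Cameron–Martin formula followed by Cauchy–Schwarz.

**(F2)** For each bounded $U$, a.s. $\sup_{z\in U,\,t\ge0}(|h_{e^{-t}}(z)|-2t)<\infty$ [Po, Lemma 2.3].

**(F3)** A centred Gaussian field on $\{1,\dots,N\}^2$ with covariance $\log(N/(1\vee|u-v|))+O(1)$ has maximum $2\log N-\frac34\log\log N$, up to a tight error [DRZ, Theorem 1.2]. So, with $\mathcal L_j=3e^{-j}\mathbb Z^2\cap[0,1]^2$, the variables $\max_{z\in\mathcal L_j}h_{e^{-j}}(z)-(2j-\frac34\log j)$, $j\ge3$, are tight.

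**(F4)** Each $\mu^\gamma$, $|\gamma|\le2$, is nonzero, locally finite and non-atomic. It is carried by the points where $h_{e^{-t}}(z)/t\to\gamma$. For $|\gamma|<2$, under $\mathbb P(dh)\mu_h^\gamma(dz)$ restricted to $B(0,2)$, the point $z$ has constant density. Given $z$, the field in $B(0,2)$ has the law of $h+\gamma\log(2/|\cdot-z|)$. See [DS, DRSV, Po]. We use versions that are jointly measurable in $(\gamma,h)$.

### Traces on circles

Let $\Theta_t(z)=h(z+e^{-t+i\,\cdot})$, viewed in the Hilbert space $H^{-1}$ of the circle, with norm $\|f\|^2=\sum_k(1+k^2)^{-1}|\hat f_k|^2$. Its $k$-th Fourier coefficient is the integral of $h$ against a measure whose logarithmic potential is $Ce^t$-Lipschitz, uniformly in $k$. Hence, locally,
$$\mathbb E\|\Theta_t(z)-\Theta_{t'}(z')\|^2\le C(|z-z'|+|t-t'|).$$
By Kolmogorov's criterion and Fernique's theorem, $\Theta$ has a locally $\frac13$-Hölder version whose local seminorms have Gaussian tails. This version is the limit of the traces of mollifications of $h$, so it commutes with translations. The path $(\Theta_t(0))_{t\in\mathbb R}$ determines $h$ away from $0$, and hence everywhere, by continuity of circle averages.

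Write $\Theta_t=X_t+L_t$, where $X_t(z)=h_{e^{-t}}(z)$. At a fixed $z$, the process $X$ has Brownian increments and $L$ is an independent stationary process. Let $P_u$ multiply the $k$-th Fourier coefficient by $e^{-|k|u}$, so that $\|P_uL_t\|\le e^{-u}\|L_t\|$. The Markov property reads
$$\Theta_{T-u}=P_u\Theta_T+\Xi^T_u,\qquad u\ge0.\tag{1}$$
Here $\Xi^T$ is the trace process of a Dirichlet GFF outside $B(z,e^{-T})$. Under $\mathsf M$ it is independent of the field inside that disc. Its constant mode is a standard Brownian motion. Its mean-zero part is independent of this Brownian motion, and its norm has Gaussian tails uniformly in $u$.

**Lemma 5.** *There is a constant $K$ with the following property. Call an integer $T$ regular at $z$ if $|X_T(z)|\le2T-T^{1/5}$ and $\|L_T(z)\|\le4K$. Then a.s., for every $z$ and all large $N$,*
$$\sum_{N<n\le2N}\|L_n(z)\|\le KN,$$
*and at least half of the integers in $(N,2N]$ are regular at $z$.*

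*Proof.* Work in a bounded set. By scaling, a union bound over $O(e^{2n})$ discs, and Borel–Cantelli, a.s. for all large $n$,
$$\|\Theta_n(z)-\Theta_n(z')\|\le n(e^n|z-z'|)^{1/3}\quad\text{whenever }|z-z'|\le e^{-n}.$$
For $N<j\le2N$, let $\mathcal G_j$ be a net of mesh $e^{-j}(2N)^{-3}$ with $O(N^6e^{2j})$ points. Moving $z$ to the nearest point of $\mathcal G_j$ changes each $\Theta_n(z)$, $N<n\le j$, by at most $1$.

At a fixed point, (1) gives $L_{n-1}=P_1L_n+\zeta_n$ with i.i.d. Gaussian $\zeta_n$. So the sum in the statement is at most $2\|L_{2N}\|+2\sum_{N<n\le2N}\|\zeta_n\|$. For large $K$, this exceeds $(K-1)N$ with probability at most $e^{-5N}$. A union bound over $\mathcal G_{2N}$ proves the first claim. In particular, at most $N/4$ indices have $\|L_n(z)\|>4K$.

Now suppose $X_n(z)>2n-n^{1/5}$ for more than $N/8$ indices in $(N,2N]$. Let $j$ be the last of them, and let $z'$ be the nearest point of $\mathcal G_j$. Put $\ell=2N^{1/5}$ and $S_n=X_n(z')-X_0(z')-2n$. By (F2), for large $N$ we have $|S_n|\le\ell$ at all these indices.

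Fix $j$ and $z'$. After tilting by $e^{2S_j+2j}$, the process $S$ is a centred Gaussian walk up to time $j$. From any starting point, its expected number of visits to $[-\ell,\ell]$ in $2N$ steps is at most $C\ell\sqrt N$. By Markov's inequality and the strong Markov property, it makes more than $N/8$ visits with probability at most $Ce^{-c\sqrt N/\ell}$. Undoing the tilt gives a factor of at most $e^{-2j+2\ell}$.

Summing over $j$ and $z'$ gives $CN^7\exp(4N^{1/5}-cN^{3/10})$, which is summable in $N$. The same argument applies to $-h$. ∎

## 3. Proof of Theorem 1

Throughout this section $\mathfrak m$ is a locally finite local measure, and $\mathbb D_t=B(0,e^{-t})$.

### 3.1 Annuli below the maximal height have little mass

Define
$$A_n=\{e^{-n-3}<|z|<e^{-n}\},\quad A_n'=\{e^{-n-5/2}<|z|<e^{-n-1/2}\},\quad A_n''=\{e^{-n-2}\le|z|\le e^{-n-1}\}.$$
For $g$ harmonic in $A_n$ and a Dirichlet GFF $\mathring h$ in $A_n$, set
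$$u_n(g)=\mathbb E\big[1\wedge\mathfrak m_{\mathring h+g}(A_n'')\big],\qquad |g|_n=\sup_{A_n'}|g|.$$

**Lemma 6.** *For all large $n$, if $|x|\le2n-n^{1/20}$ and $|g-x|_n\le n^{1/50}$, then $u_n(g)\le n^{-2}$.*

*Proof.* Multiply $g-g'$ by a smooth cutoff supported in $A_n'$ and equal to $1$ near $A_n''$. By (L), (F1) and interior gradient estimates,
$$u_n(g)\le u_n(g')^{1/2}\exp(C_1|g-g'|_n^2),\tag{2}$$
with $C_1$ universal. Fix $\delta=(16C_1)^{-1/2}$. Constants below do not depend on $n$ or $x$.

We will find many disjoint annuli at height close to $x$. Assume $x\ge0$; for $x<0$, use the minimum in (F3) instead. Choose $j\ge3$ with $|2j-\frac34\log j-x|\le C$. Then $k:=n-j\ge n^{1/20}/3$ for large $n$.

Sample $h$ from $\mathbb P$, and condition on the field outside the disjoint discs $B(z,e^{-j})$, $z\in\mathcal L_j$. This determines the point $z^*\in\mathcal L_j$ that maximizes $X_j$. By (F3) and a union bound, with probability at least $1/2$,
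$$|X_j(z^*)-x|\le C\quad\text{and}\quad\|L_j(z^*)\|\le n.$$
On this event, the harmonic part of $h$ in $B(z^*,e^{-j})$ is within a constant of $x$ on $B(z^*,e^{-j}/n)$.

In the latter disc place $J\ge ce^{2k}/n^2\ge e^k$ disjoint translates of $A_n$, at deterministic offsets from $z^*$. Apply the Markov property in these annuli, and call the harmonic parts of $h$ there $g_1,\dots,g_J$.

Consider the contribution to $g_i$ of the Dirichlet GFF in $B(z^*,e^{-j})$. At a point of the translate of $A_n'$, it is a centred Gaussian with variance at most $k+C$. Its oscillation over that translate has bounded mean: by Jensen's inequality this mean is at most the one for the whole-plane GFF, which is scale invariant. Hence each event $\{|g_i-x|_n\le\delta\sqrt k\}$ has conditional probability at least some $p>0$.

It follows that the event $G$ that at least $pJ/2$ of these events occur has probability at least $p/4$.

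Let $u_*=\inf\{u_n(g'):|g'-x|_n\le\delta\sqrt k\}$. Choose $R$ such that $Z:=\mathfrak m_h(B(0,2))$ exceeds $R$ with probability at most $p/8$. Given $z^*$ and the $g_i$, the masses of the translates of $A_n''$ are independent by (L). Their truncated means are $u_n(g_i)$ by (T). Since $1-e^{-y}\ge\frac12(1\wedge y)$,
$$e^{-R}p/8\le\mathbb E[e^{-Z}\mathbf 1_G]\le\exp(-pJu_*/4).$$
Thus $u_*\le Ce^{-k}$. For large $n$ we have $n^{1/50}\le\delta\sqrt k$, so (2) gives
$$u_n(g)\le Ce^{-k/2+4C_1\delta^2k}=Ce^{-k/4}\le n^{-2}.\qquad∎$$

### 3.2 The Palm measure

Let $\theta_z=(h(z+\cdot),\mathfrak m_h(z+\cdot))$. By (T), the pair $(h,\mathfrak m_h)$ is stationary under $\mathsf M$. Its Palm measure [Me] is the measure $\mathsf N$ on pairs $(h,m)$ satisfying
$$\mathsf M\Big[\int G(\theta_z,z)\,\mathfrak m_h(dz)\Big]=\int\mathsf N[G(\cdot,z)]\,dz\qquad(G\ge0).\tag{3}$$
Under $\mathsf N$, the processes $X,L,\Xi$ are taken at the origin. Since (F2) and Lemma 5 hold at all points simultaneously, they hold at the origin $\mathsf N$-a.e. Let $\mathcal I_T$ be the $\sigma$-algebra generated by $h|_{\mathbb D_T}$ and $m|_{\mathbb D_T}$.

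**Lemma 7.** *(a) Under $\mathsf N$, the process $\Xi^T$ is independent of $\mathcal I_T$ and has its usual law. That is, their joint distribution is the corresponding product measure.*

*(b) For each $n$, $m|_{A_n}=\mathfrak m_{h|_{A_n}}$ holds $\mathsf N$-a.e.*

*Proof.* Compute $\mathsf N$ from (3) by integrating over a small disc $S$. Take $S$ so small that, for all $z\in S$, its closure lies in $B(z,e^{-T})$ and is disjoint from $z+\overline{A_n}$.

Write $h=\mathfrak h+\mathring h$. Here $\mathring h$ is a Dirichlet GFF outside $\overline S$, and $\mathfrak h$ is independent of it, harmonic outside $\overline S$, and bounded at infinity. By (L), $\mathfrak m_h|_S$ is a function of $\mathfrak h$. So under $\mathbf 1_S(z)\mathfrak m_h(dz)\mathsf M(dh)$, the field $\mathring h$ keeps its law and is independent of $(\mathfrak h,z)$.

Fix $(\mathfrak h,z)$. The function $\mathfrak h$ contributes nothing to $\Xi^T(z)$. By the Markov property of $\mathring h$, the process $\Xi^T(z)$ has its usual law and is independent of $h|_{B(z,e^{-T})}$. By (L) for rational discs, this restriction determines $\mathfrak m_h|_{B(z,e^{-T})}$. This proves (a).

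For (b), keep $(\mathfrak h,z)$ fixed and apply (L) and (T) to the field $(\mathfrak h+\mathring h)|_{\mathbb C\setminus\overline S}$. ∎

### 3.3 The Palm measure is finite below a barrier

For integers $a\ge2$, put
$$E_{a,T}=\{|X_0|\le a,\ |X_t|<2(t+a)\text{ for }0\le t\le T\},\qquad E_a=\bigcap_TE_{a,T}.$$
By (F2), the events $E_a$ increase to a set of full $\mathsf N$-measure.

**Lemma 8.** *Let $X$ be a Brownian bridge on $[0,T]$ with $|X_0|\le a$ and $0\le X_T<2(T+a)$.*

*(a) Given that $X$ stays below $2(t+a)$, it stays above $-2(t+a)$ with probability at least $1/2$.*

*(b) Suppose also that $X_T\le2T-T^{1/5}$, and condition on $E_{a,T}$. The probability that*
$$|X_n|\le2n-n^{1/20}\quad\text{and}\quad|X_{n+3}-X_n|\le\log n\tag{4}$$
*for all integers $n\in[n_0,T-3]$ tends to $1$ as $n_0\to\infty$, uniformly in $T\ge n_0$ and in the endpoints.*

*Proof.* Conditioned to stay positive, $Y_t=2(t+a)-X_t$ is a three-dimensional Bessel bridge from $Y_0\in[a,3a]$ to $y:=Y_T\le2(T+a)$. Therefore
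$$Y_t=\big|(1-t/T)V+(t/T)\,y\,\mathbf e_1+\beta_t\big|,$$
where $\beta$ is a standard Brownian bridge in $\mathbb R^3$ and $V$ is independent with $|V|=Y_0$. In particular, $X_t\ge-a-|\beta_t|$.

A one-dimensional bridge from $0$ to $0$ crosses a line $u+vt$, with $u,v>0$, with probability at most $e^{-2uv}$. So $|\beta_t|<a+2t$ for all $t$, except with probability at most $6e^{-4a/3}<1/2$. This proves (a).

By (a), it suffices to prove (b) for the Bessel bridge. The lower bound on $X_n$ and the increment bound fail with summable probabilities, by Gaussian tails. The upper bound on $X_n$ fails when $Y_n<2a+n^{1/20}$.

For $n\le T/2$, bounding the three-dimensional Gaussian density shows that this has probability at most $Cn^{3/20-3/2}$, which is summable. For $n>T/2$ and large $T$, use $y\ge T^{1/5}$: the Gaussian mean is at distance at least $y/4$ from the ball in question. These indices contribute at most
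$$CT^{3/20}\sum_{i\ge1}i^{-3/2}e^{-y^2/(32i)}\le CT^{3/20}/y\le CT^{-1/20}.\qquad∎$$

**Proposition 9.** *If a.s. every atom of $\mathfrak m_h$ has mass less than $1$, then $\mathsf N(E_a)<\infty$ for every $a$.*

*Proof.* Let $R_T\in\mathcal I_T$ be the event that $T$ is regular and $m(\mathbb D_T)\le1$. On $R_T$, condition on $\mathcal I_T$, on $X_0$, and on $E_{a,T}$. By Lemma 7(a), $X|_{[0,T]}$ is then the conditioned bridge of Lemma 8(b), up to sign. The process $(L_t)_{t\le T}$ is independent of it and is given by (1).

Let $G_n$ be the event that (4) holds and $\|L_n\|,\|L_{n+3}\|\le\log n$. For a large $n_0$, not depending on $T$, all the $G_n$ with $n_0\le n\le T-3$ hold with conditional probability at least $3/4$.

Condition further on the field outside $A_n$. The field in $A_n$ is then a Dirichlet GFF plus a harmonic function $g$, conditioned to respect the barrier during $[n,n+3]$. On $G_n$, this last event has probability at least $1/2$, and $|g-X_n|_n\le C\log n$. Lemmas 6 and 7(b) show that $\mathbf 1_{G_n}(1\wedge m(A_n''))$ has conditional mean at most $2n^{-2}$.

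The sets $A_n''$, $n_0\le n\le T-3$, cover $\mathbb D_{n_0+1}\setminus\mathbb D_{T-1}$. Taking $n_0$ large and using Markov's inequality, we obtain
$$\mathsf N(R_T\cap E_{a,T})\le2\,\mathsf N(H_T),$$
where
$$H_T=\{|X_0|\le a,\ m(\mathbb D_{n_0+1}\setminus\mathbb D_{T-1})\le1,\ m(\mathbb D_T)\le1\}.$$

We bound $\mathsf N(H_T)$ by a covering argument. Let $S$ be a square of diameter less than $e^{-n_0-1}$, and let $Z=\{z\in S:\theta_z\in H_T\}$. If $z_0\in Z$, then $\mathfrak m_h(S\setminus B(z_0,e^{1-T}))\le1$. The disc $B(z_0,e^{1-T})$ is covered by $100$ sets of diameter less than $e^{-T}$, and each of them that meets $Z$ has mass at most $1$. So $\mathfrak m_h(Z)\le101$.

The set $Z$ is empty unless $\inf_{z\in S}|X_0(z)|\le a$, and this event has finite $\mathsf M$-measure. By (3), $\sup_T\mathsf N(H_T)<\infty$.

Finally, $m(\mathbb D_T)\le1$ for all large $T$, $\mathsf N$-a.e., because $m(\{0\})<1$. Lemma 5 and Fatou's lemma give
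$$\tfrac12\mathsf N(E_a)\le\liminf_{N\to\infty}\frac1N\sum_{N<T\le2N}\mathsf N(R_T\cap E_{a,T})<\infty.\qquad∎$$

### 3.4 Identification

A *cylinder function* is a bounded continuous function of finitely many Fourier coefficients of $\Theta$ at finitely many times.

**Lemma 10.** *Suppose $\mathsf N(E_a)<\infty$. Then $\Gamma=\lim_nX_n/n\in[-2,2]$ exists a.e. on $E_a$. For each cylinder function $G$ there is a bounded measurable function $\mathsf K_aG$ on $[-2,2]$, not depending on $\mathfrak m$, such that*
$$\mathsf N[G;E_a]=\mathsf N[\mathsf K_aG(\Gamma);E_a].$$

*Proof.* Work under $\mathsf N(\cdot\mid E_a)$. The constraints after time $T$ are $\mathcal I_T$-measurable. So, given $\mathcal I_T$, the path $(\Theta_t)_{t\le T}$ has the law (1) conditioned on $E_{a,T}$. In particular, $X$ and $L$ remain conditionally independent. By reverse martingale convergence, conditional expectations given $\mathcal I_T$ converge a.s. as $T\to\infty$ through the integers.

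By Lemma 5, $\|P_{T-t}L_T\|\le e^{t-T}\|L_T\|\to0$. Hence the conditional law of $L$ converges to its stationary law.

For $X$, fix $s>0$. Given $X_s=y$, the path before time $s$ is a backward Brownian motion conditioned on $E_{a,s}$. Let $q_s(y)$ be the probability of that event, which is positive for $|y|<2(s+a)$. It remains to find the law of $X_s$. Put
$$u=\frac{y}{s+a},\qquad v=\frac{X_T}{T+a},\qquad\tau=\frac1{s+a}-\frac1{T+a}.$$
If $X$ is a Brownian bridge on $[s,T]$, then $X_t/(t+a)$, in the time $1/(t+a)$, is a Brownian bridge of duration $\tau$. The barrier becomes the interval $(-2,2)$. Moreover,
$$\frac{(X_T-y)^2}{T-s}=\frac{(u-v)^2}{\tau}-\frac{y^2}{s+a}+\frac{X_T^2}{T+a}.$$
Expand the Dirichlet heat kernel of $(-2,2)$ in the eigenfunctions $\varphi_j(u)=\sin(j\pi(u+2)/4)$. The conditional density of $X_s$ is then proportional to
$$q_s(y)\,e^{y^2/(2(s+a))}\sum_{j\ge1}e^{-j^2\pi^2\tau/32}\,\varphi_j(u)\,\frac{\varphi_j(v)}{\varphi_1(v)}.\tag{5}$$

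The ratios $\varphi_j/\varphi_1$ extend continuously to $[-2,2]$ and are bounded by $j$. So, along any subsequence on which $v$ converges in $[-2,2]$, the function (5) converges uniformly to a nonzero limit.

Different limits of $v$ give non-proportional functions, since $\varphi_2(v)/\varphi_1(v)=2\cos(\pi(v+2)/4)$ is injective. The conditional laws converge a.s., so $v$ converges a.s. Call its limit $\Gamma$. The limiting conditional expectation of $G$ is the function of $a$ and $\Gamma$ just described, which does not involve $\mathfrak m$. ∎

Let $\mathsf N_\gamma$ be the Palm measure of $\mu^\gamma$. We claim that for each sufficiently large $a$,
$$c_a\,w(\gamma)\le\mathsf N_\gamma(E_a)\le C_a\,w(\gamma)\qquad(|\gamma|\le2).\tag{6}$$
For $\gamma=\pm2$, the upper bound is Proposition 9, and the lower bound holds because the $E_a$ exhaust the space.

For $|\gamma|<2$, (F4) shows that under $\mathsf N_\gamma$ the value $X_0$ has distribution $e^{\gamma x}dx$, and $(X_t)_{t\ge0}$ is a Brownian motion with drift $\gamma$. For $\gamma\in(0,2)$ and $|x|\le a$, it stays below $2(t+a)$ with probability $1-e^{-2(2-\gamma)(2a-x)}$, which is comparable to $2-\gamma$. Since $X_T\ge0$ eventually, Lemma 8(a) shows that the lower barrier costs at most a factor of $2$. Negative $\gamma$ are symmetric. For $\gamma=0$ the survival probability is at least $1-2e^{-4a}$. This proves (6).

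*Proof of Theorem 1.* First suppose that all atoms have mass less than $1$, so that Proposition 9 applies. By (F4), $\Gamma=\gamma$ a.e. under $\mathsf N_\gamma$. Lemma 10, applied to $\mu^\gamma$, therefore gives
$$\mathsf K_aG(\gamma)=\mathsf N_\gamma[G;E_a]/\mathsf N_\gamma(E_a).$$
For large $a$, define
$$\lambda_a(d\gamma)=\mathsf N(E_a,\ \Gamma\in d\gamma)\,/\,\mathsf N_\gamma(E_a).\tag{7}$$
By Lemma 10 applied to $\mathfrak m$, the field marginals of $\mathsf N$ and $\int\mathsf N_\gamma\,\lambda_a(d\gamma)$ agree on $E_a$. Restricting this identity from $E_{a+1}$ to $E_a$ shows that $\lambda_a=\lambda$ does not depend on $a$. So the field marginals agree everywhere, and $\int w\,d\lambda<\infty$ by (6).

By (3), we get an equality of measures in $(h,z)$:
$$\mathsf M(dh)\,\mathfrak m_h(dz)=\mathsf M(dh)\int\mu_h^\gamma(dz)\,\lambda(d\gamma).$$
Both random measures are functions of $h$, so they coincide $\mathsf M$-a.e. Formula (7) gives uniqueness.

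For general $\mathfrak m$, delete the atoms of mass at least $k$ and divide by $k$. The result is a local measure to which the previous case applies. It is a mixture of non-atomic measures, hence non-atomic. Since $k$ is arbitrary, $\mathfrak m$ has no atoms, and the previous case applies to $\mathfrak m$ itself.

Conversely, suppose $\int w\,d\lambda<\infty$. The mixture satisfies (L) and (T) by Fubini's theorem. By (3) and (6), it gives finite mass to $\{z\in U:\theta_z\in E_a\}$ for each bounded $U$. By (F2), this set is all of $U$ once $a$ is large. ∎

## 4. Proof of Theorem 3

We use the following properties of the metric, whose exponent is $\xi=\xi(Q)>0$.

**(M1)** $D_h$ is a length metric whose internal metric in an open set is determined by the field there. Adding a continuous function $f$ to $h$ multiplies the length element by $e^{\xi f}$. For fixed $b$ and $r$, a.s. $D_{h(b+r\cdot)+Q\log r}(z,w)=D_h(b+rz,b+rw)$ [DG]. By locality, lengths of paths are defined for any field.

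**(M2)** In a connected open set, the internal distance between two disjoint, connected, compact, non-singleton sets has all positive moments [Pf, Proposition 1.8]. By concatenating crossings, so does the infimal length of a loop around an annulus.

**(M3)** A.s. $D_h$-continuous paths are Euclidean continuous, and the rational points are non-singular and $D_h$-dense among the non-singular points [Pf, Propositions 1.10, 1.11, 1.13].

We prove (ii). Assume that the non-singular points have positive mass with positive probability. Fix $\eta>0$ and $\alpha\in(Q,2)$, and set $d=\alpha-Q>0$.

### Step 1. A configuration of positive probability

Let $B_i=B(\frac12,\frac i{20})$ for $i=1,\dots,4$. For a field $g$, define the event
$$\mathcal T(g)=\Big\{\mathfrak m_g\big(\{z\in B_1:D_g(z,\partial B_3)<\eta\}\big)>\varepsilon\Big\},$$
which depends only on $g|_{B_4}$.

Every non-singular point starts a non-constant path of length less than $\eta$. So these points are covered by the sets $\{z\in b+rB_1:D_h(z,b+r\partial B_3)<\eta\}$, with $b$ and $r<1$ rational. By (T), (S) and (M1), there are $\varepsilon>0$, $b$ and $r$ for which $\mathcal T(h(b+r\cdot)+Q\log r)$ has positive probability. Fix this $\varepsilon$.

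Let $\tilde h$ be a whole-plane GFF with $\tilde h_1(0)=0$, and define
$$\Psi=\begin{cases}\tilde h-\alpha\log|\cdot|&\text{on }0<|z|\le1,\\ \tilde h-\tilde h_{|\cdot|}(0)-(Q+d/2)\log|\cdot|&\text{on }|z|>1.\end{cases}$$
By mutual absolute continuity on $B_4$, the event $\mathcal T(\Psi)$ has positive probability.

Let $\Lambda(\Psi)$ be the sum of the infimal $D_\Psi$-lengths of:

- a loop around $B_3\setminus\overline{B_2}$;
- a path from $\partial B_2$ to $\{|z|=e\}$ in $\{\operatorname{Re}z>1/4,\ |z|\le e\}\setminus B_2$;
- for each $k\ge0$, a loop around $\{e^k<|z|<e^{k+1}\}$ and a crossing of $\{e^k<|z|<e^{k+2}\}$.

By (M1), the $k$-th term in the last item has the law of $e^{-\xi dk/2}$ times the term $k=0$. That term has finite mean by (M1) and (M2). So $\Lambda(\Psi)<\infty$ a.s.

Choose $K'$ such that $\mathcal T(\Psi)\cap\{\Lambda(\Psi)<K'\}$ has positive probability. Then choose $M\ge1$ with $e^{\xi(2-M)}K'<\eta$. We claim that
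$$p_1:=\inf_{y\in[-M,1-M]}\mathbb P\big(\mathcal T(\Psi+y),\ \Lambda(\Psi)<K'\big)>0.\tag{8}$$
Take $\phi\in C_c^\infty(B_2)$ with $0\le\phi\le1$ and $\phi=1$ on $B_1$. Then $\Lambda(\Psi+y\phi)=\Lambda(\Psi)$. For $y\le0$, the field $\Psi+y$ agrees with $\Psi+y\phi$ on $B_1$ and is no larger elsewhere. So $\mathcal T(\Psi+y\phi)$ a.s. implies $\mathcal T(\Psi+y)$. Now (F1) gives (8).

### Step 2. The configuration occurs near an $\alpha$-thick point

**Lemma 11.** *There is $p_2>0$ such that the following holds for all sufficiently negative $x$, with $g=\tilde h-\alpha\log|\cdot|+x$. With probability at least $p_2$, there are a set $W\subset B(0,1/20)\setminus\{0\}$ with $\mathfrak m_g(W)>\varepsilon$ and a loop around $\{e^{-1}<|z|<1\}$ such that each point of $W$ is joined to each point of the loop by a path of $D_g$-length at most $2\eta$ in $\{0<|z|\le1\}$.*

*Proof.* Let $Y_t=x+\tilde h_{e^{-t}}(0)+d\,t$, a Brownian motion with drift $d$. For $n\ge3$, let
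$$J_n=\Big\{Y_n\in[-M,1-M],\quad Y_{n-s}\le Y_n+1-\tfrac d2s\ \text{ for }0\le s\le n\Big\}.$$
If $J_n$ and $J_{n'}$ both occur, then $|n-n'|\le4/d$. So $\sum_n\mathbf 1_{J_n}\le1+4/d$.

There are at least $c\sqrt{|x|}$ integers $n$ with $|x+M+dn|\le\sqrt{|x|}$. For each of them, $Y_n\in[-M,1-M]$ with probability at least $c/\sqrt{|x|}$. Given such a value, $Y$ is a bridge with slope at least $3d/4$, so the second condition holds with probability at least $1-e^{-d/2}$. Hence $\sum_n\mathbb P(J_n)\ge c'>0$, uniformly in sufficiently negative $x$.

Let $g_n=g(e^{-n}\cdot)-Qn$. Build $\Psi_n$ from $\tilde h(e^{-n}\cdot)-\tilde h_{e^{-n}}(0)$ in the way $\Psi$ was built from $\tilde h$. Then $\Psi_n$ has the law of $\Psi$ and is independent of $Y|_{[0,n]}$. In the unit disc, $g_n=\Psi_n+Y_n$. For $|z|=e^s$ with $0\le s\le n$,
$$g_n-\Psi_n=Y_{n-s}+\tfrac d2s.$$
So on $J_n$ we have $g_n\le\Psi_n+2-M$ throughout $\{0<|z|\le e^n\}$.

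By (8), given $J_n$, the event $\mathcal T(g_n)\cap\{\Lambda(\Psi_n)<K'\}$ has probability at least $p_1$. On this event, choose nearly optimal loops and paths in the definition of $\Lambda(\Psi_n)$, keeping those in $\{|z|\le e^n\}$. They form a connected network of total $D_{g_n}$-length less than $\eta$. It includes a loop around $\{e^{n-1}<|z|<e^n\}$, and every path from $B_1$ to $\partial B_3$ meets it.

Scaling back by (S) and (M1) gives the required set and loop. Summing over $n$, we may take $p_2=p_1c'/(1+4/d)$. ∎

### Step 3. Removing the logarithmic singularity

Define the event
$$\mathcal A(g)=\Big\{\mathfrak m_g\big(\{0<|z|<2:\ D_g(0,z;B(0,2))\le3\eta\}\big)>\varepsilon\Big\},$$
where $D_g(\cdot,\cdot;U)$ is the internal metric in $U$.

Sample $(h,z)$ from the probability measure $\widehat{\mathbb P}$ proportional to $\mathbb P(dh)\mu_h^\alpha(dz)$ on $\{1/10<|z|<1/5\}$. This uses $\alpha<2$. By (F4), given $z$, the field $h(z+\cdot)+x$ in the unit disc is the field of Lemma 11 with $x$ shifted by an independent Gaussian of fixed law.

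Lemma 11 only concerns regions away from $z$. There, (L) and (T) apply to the conditional field, as in Lemma 7. The set $W$ it produces avoids $0$. The loop it produces surrounds $0$ and lies in $B(0,3/2)$. Moreover,
$$D_{h+x}(0,\partial B(0,3/2))=e^{\xi x}D_h(0,\partial B(0,3/2))\to0\quad\text{a.s. as }x\to-\infty.$$
Hence $\widehat{\mathbb P}(\mathcal A(h+x))\ge p_2/2$ for all sufficiently negative $x$.

The $h$-marginal of $\widehat{\mathbb P}$ is absolutely continuous with respect to $\mathbb P$ and does not depend on $x$. So there is $p_3>0$ with
$$\mathbb P(\mathcal A(h+x))\ge p_3\quad\text{for all sufficiently negative }x.\tag{9}$$

### Step 4. A zero–one law

On $B(0,2)$, the field $h(r\cdot)+Q\log r$ is a copy of $h$ plus the independent constant $h_{2r}(0)+Q\log r$. This constant tends to $-\infty$ as $r\to0$. By (9), with probability at least $p_3$, the event $\mathcal A(h(r\cdot)+Q\log r)$ holds for infinitely many $r\in\{e^{-j}:j\ge1\}$. The germ $\sigma$-algebra $\bigcap_r\sigma(h|_{B(0,r)})$ is trivial (see [HS, Lemma 2.2]), so this happens a.s.

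By (S) and (M1), the sets
$$W_r=\{0<|z|<2r:\ D_h(0,z;B(0,2r))\le3\eta\}$$
therefore have mass greater than $\varepsilon$ for arbitrarily small $r$. They decrease to the empty set as $r\downarrow0$. By continuity from above, every $W_r$ has infinite mass.

This conclusion is local, so by (T) it holds a.s. at every rational point and for every rational $\eta>0$. By (M3), every ball with positive radius and non-singular centre contains a ball with rational centre. This proves (ii).

For (i), run the same proof with every condition on distances deleted. That is, take $\mathcal T(g)=\{\mathfrak m_g(B_1)>\varepsilon\}$, $M=1$, and $\mathcal A(g)=\{\mathfrak m_g(B(0,2)\setminus\{0\})>\varepsilon\}$. ∎

## 5. Proof of Theorem 4

Let $W_{\mathbf q}(p)$ be the Boltzmann partition function, and let
$$\Phi_{\mathbf q}(x)=1+\sum_{k\ge1}\binom{2k-1}{k}q_kx^k.$$
Let $Z_{\mathbf q}$ be the least positive fixed point of $\Phi_{\mathbf q}$. We use two standard facts [Cu, Chapter 3]:

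- $W_{\mathbf q}(p)\le(4x)^p$ whenever $\Phi_{\mathbf q}(x)\le x$;
- $W_{\mathbf q}(p)^{1/p}\to4Z_{\mathbf q}$.

The associated offspring law is $\mu_{\mathbf q}(k)=\binom{2k-1}{k}q_kZ_{\mathbf q}^{k-1}$ for $k\ge1$. Its mean is $\Phi'_{\mathbf q}(Z_{\mathbf q})$.

**The conditioned gasket.** Write $\mathbb E_k$ for expectation over a ring with outer half-length $k$. Put $F(0)=1$ and $q_k'=q_k\mathbb E_k[F(\ell)]$. Summing over gaskets shows that
$$F(p)=W_{\mathbf q'}(p)/W_{\mathbf q}(p),$$
and that the conditioned gasket is $\mathbf q'$-Boltzmann, as in [BGS, Proposition 6.2].

By hypothesis, $\mathbf q'\le\mathbf q$ and $\mathbf q'\ne\mathbf q$. Hence $F(p)<1$ for every $p\ge1$. Write $Z=Z_{\mathbf q}$ and $Z'=Z_{\mathbf q'}$. Since $\Phi_{\mathbf q'}(Z)<Z$, we have $Z'<Z$, and $\Phi'_{\mathbf q'}(Z')<1$ by convexity. So $\mathbf q'$ is subcritical, $\mu_{\mathbf q'}(k)\le(Z'/Z)^{k-1}$, and
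$$F(p)^{1/p}\to Z'/Z<1.$$
In particular, $\sqrt{F(\ell)}\le e^{-c\ell}$ for some $c>0$. This also identifies the rate in [BGS, Proposition 1.3] as $\log(Z/Z')$.

**An exponential moment.** Put $q_k^\varepsilon=q_k\mathbb E_k[e^{\varepsilon(k+\ell)}\sqrt{F(\ell)}]$. By Jensen's inequality, $q_k^0\le\sqrt{q_kq_k'}$. By Cauchy–Schwarz,
$$\Phi_{\mathbf q^0}(\sqrt{ZZ'})<\sqrt{ZZ'},\qquad W_{\mathbf q^0}(p)<\sqrt{W_{\mathbf q}(p)W_{\mathbf q'}(p)}\quad(p\ge1).\tag{10}$$
Both inequalities are strict, because the two series being compared have different sums but share a term equal to $1$: the constant term, or the weight of a tree.

Fix $x\in(Z',\sqrt{ZZ'})$ with $\Phi_{\mathbf q^0}(x)<x$. For $\varepsilon<c$ we have $q_k^\varepsilon\le e^{\varepsilon k}q_k$. Since $x<Z$, dominated convergence gives $\Phi_{\mathbf q^\varepsilon}(x)<x$ for small $\varepsilon$. So $W_{\mathbf q^\varepsilon}(p)\le(4x)^p$, and
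$$W_{\mathbf q^\varepsilon}(p)/W_{\mathbf q}(p)\le\sqrt{F(p)}\tag{11}$$
for all large $p$. By (10), decreasing $\varepsilon>0$ makes (11) hold for every $p$.

Let $\Sigma$ be the sum of $k+\ell$ over all rings. Induction on the number of generations, using (11), followed by monotone convergence, gives
$$\mathbb E\big[e^{\varepsilon\Sigma};\ \text{the map is finite}\big]\le\sqrt{F(p)}.$$

**The faces are small.** Now condition on finiteness. For a face $f$ of the gasket, let $\Sigma_f$ be the sum of $k+\ell$ over the rings in $f$, including its own ring. If $f$ has half-degree $k$, the last bound gives $\mathbb E[e^{\varepsilon\Sigma_f}\mid\text{gasket}]\le q_k^\varepsilon/q_k'$.

By [BGS, Proposition 4.7 and Lemma 4.9], the half-degrees of the gasket faces are encoded by a random walk with steps $\mu_{\mathbf q'}(\cdot+1)$, stopped on hitting $-p$. The encoding has density bounded uniformly in $p$, and the hitting time has mean $O(p)$. By Wald's identity, the expected number of faces of half-degree $k$ is at most $Cp\,\mu_{\mathbf q'}(k)$. Therefore
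$$\mathbb E\sum_fe^{\varepsilon\Sigma_f}\le Cp\,\Phi_{\mathbf q^\varepsilon}(Z')\le C'p.$$
So $\max_f\Sigma_f\le(2/\varepsilon)\log p$ with probability tending to one. Counting the edges of the inserted Boltzmann maps, and using the bound on ring sizes, shows that $f$ contains at most $C\Sigma_f$ vertices. This is the first assertion.

**The scaling limit.** Section 7 of [BGS] deduces convergence to the CRT from three properties of the conditioned map:

1. the gasket is a subcritical Boltzmann map with $\mu_{\mathbf q'}([k,\infty))=o(1/k)$;
2. given the gasket, its faces are filled independently, with laws depending only on their degrees;
3. the largest filling has $o(\sqrt p)$ vertices in probability.

The second holds by construction, and we have proved the other two. ∎
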